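\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\oGr}{\overline{\mathrm{Gr}}{}}
\newcommand{\NE}{\mathrm{NE}}
\newcommand{\nov}{[\![\NE]\!]}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sR}{\mathscr R}
\newcommand{\sA}{\mathscr A}
\newcommand{\sB}{\mathscr B}
\newcommand{\cS}{\mathcal S}
\newcommand{\bS}{\mathbb S}
\newcommand{\cE}{\mathcal E}
\newcommand{\M}{\mathsf M}
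\newcommand{\ev}{\mathrm{ev}}

\title{Toda Lattices, Affine Grassmannians and\\ Quantum Rings of Group Compactifications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Peterson's theorem and its $K$-theoretic analogue identify the quantum rings of $G/B$ with the homology and $K$-homology of the affine Grassmannian, once the $\tau$-functions of the Toda lattice are inverted. We extend ``quantum equals affine'' to every regular compactification $X$ of a connected reductive group $G$, and there the $\tau$-functions need not be inverted. The $T\times G$-equivariant quantum cohomology and quantum $K$-ring of $X$ are completed Rees algebras of $H_*^T(\Gr_G)$ and $K_*^T(\Gr_G)$, and the $\tau$-functions lift the boundary divisors. In cohomology we also prove an explicit mirror theorem for $X$, and we present its quantum cohomology by the conserved quantities of two coupled Toda lattices. When $G$ is a torus, these are Givental's toric mirror theorem and Batyrev's presentation. When $G$ is adjoint, they determine the quantum cohomology of the wonderful compactification in all Lie types.

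\smallskip
\noindent\emph{2020 Mathematics Subject Classification:} 14N35; 14M27; 14N15; 37K10.
\end{abstract}

\section{Introduction}

Let $G$ be a connected reductive group of rank $r$ over $\C$, with Borel subgroup $B$, maximal torus $T\subset B$ and Weyl group $W$. By a theorem of Peterson~\cite{Pe} (see~\cite{LS}), the Pontryagin ring $H_*^T(\Gr)$ of the affine Grassmannian $\Gr=\Gr_G$ agrees with the quantum cohomology of $G/B$ after localization. The $K$-theoretic statement was conjectured by Lam, Li, Mihalcea and Shimozono~\cite{LLMS}. It was proved by Kato~\cite{Ka}, and again by Chow and Leung~\cite{CL}.

For $G=\mathrm{SL}_n$, Ikeda, Iwao, Naito and Yamaguchi~\cite{IINY}, following~\cite{IIM}, made the equivariant $K$-theoretic isomorphism explicit by solving the relativistic Toda lattice. The Novikov variables go to ratios $\tau_{i-1}\tau_{i+1}/\tau_i^2$ of $\tau$-functions, and the localization removes the divisors where the solutions blow up. So the flag variety accounts for only an open part of the affine side. One may ask whether the whole affine side is the quantum ring of some variety, and what the $\tau$-functions mean on that variety.

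We show that the variety is $G$ itself, suitably compactified, and that the $\tau$-functions are its boundary divisors. We then use this to compute the genus-zero Gromov--Witten theory of the compactification. For a torus this is the theory of toric manifolds, due to Batyrev~\cite{Ba} and Givental~\cite{Gi3}, and recast in terms of Seidel elements by McDuff and Tolman~\cite{MT} and Iritani~\cite{Ir}. For a general reductive group the classical rings are known~\cite{BDP,Br,Um}, but we are not aware of an earlier description of the quantum ones. A different extension of Peterson's theory, to Schubert varieties, has been proposed by Li, Rietsch and Yang~\cite{LRY}.

\subsection{Regular compactifications}

Throughout, $X$ is a projective \emph{regular compactification} of $G$, that is, a smooth projective toroidal $G\times G$-variety with open orbit $G$. Its boundary is a simple normal crossing divisor $D_1\cup\dots\cup D_m$ whose strata are the orbits. Examples are the smooth projective toric varieties, and the wonderful compactifications of adjoint groups~\cite{DP}, such as the variety of complete collineations.

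Let $N$ be the cocharacter lattice of $T$, let $\ft=N\otimes\Q$, and let $Q_+^\vee\subset N$ be the monoid generated by the simple coroots $\alpha_i^\vee$. For $\nu\in N$, the arc $s\mapsto\nu(s)$ has a limit $\nu(0)\in X$. Let $n_j(\nu)$ be its order of contact with $D_j$ at $s=0$, and put
\[
n(\nu)=(n_1(\nu),\dots,n_m(\nu)),\qquad X_\nu=\overline{B\,\nu(0)\,G}.
\]
For each $j$ there is a unique dominant $v_j\in N$ such that $n(v_j)$ is the $j$-th unit vector.

We identify a curve class $d$ with the vector $(D_j\cdot d)_j\in\Z^m$ and record it by the monomial $y^d=y_1^{d_1}\cdots y_m^{d_m}$. Let $\NE\subset\Z^m$ be the monoid of effective classes, and $\fm$ the ideal generated by the $y^d$ with $0\ne d\in\NE$. The letter $h$ stands for cohomology $H$ or for $K$-theory $K$, with rational coefficients, and $[Z]$ is the fundamental class or the structure sheaf of a subvariety $Z$. Let $\eta\in h_{G\times G}(X)\nov$ have no constant term. We write $Qh_{T\times G}(X)_\eta$ for $h_{T\times G}(X)\nov$ with the big quantum product $\star_\eta$. The small quantum ring is the case $\eta=0$.

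\subsection{The Peterson map for $X$: Abstract form}

Let $\xi_\nu$ $(\nu\in N)$ be the Schubert basis of $h_*^T(\Gr)$ over $h_T=h_T(\mathrm{pt})$. For dominant $\lambda$ we put $\tau_\lambda=\xi_\lambda=[\oGr^\lambda]$, and we abbreviate $\tau_j=\tau_{v_j}$. Define the \emph{Rees algebra}
\[
\sR=\bigoplus_{\nu\in N}h_T[\NE]\,y^{n(\nu)}\xi_\nu\ \subset\ h_*^T(\Gr)\big[y_1^{\pm1},\dots,y_m^{\pm1}\big].
\]
For $h=H$, let $\widehat\sR$ be its $\fm$-adic completion. For $h=K$, we invert the elements $1-y_j\tau_j$ before completing; they will lift the line bundles $\mathscr O(-D_j)$.

\begin{Theorem}\label{thm:main}
Let $h$ be $H$ or $K$. For every $\eta$ there is an isomorphism of $h_T\nov$-algebras
\[
\Phi\colon\ \widehat\sR\longrightarrow Qh_{T\times G}(X)_\eta
\]
such that, for all $\nu\in N$,
\begin{equation}\label{eq:schubert}
\Phi\big(y^{n(\nu)}\xi_\nu\big)\equiv[X_\nu]\prod_{j:\ n_j(\nu)>0}[D_j]^{\,n_j(\nu)-1}\pmod\fm .
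\end{equation}
\end{Theorem}

\subsection{Mirror theorem}

In the rest of the introduction $h=H$. We regard the equivariant parameters of the two factors of $T\times T$ as variables $a,b\in\ft$. For a linear form $\chi$ and $d\in\Z$, put
\begin{equation}\label{eq:gamma}
\gamma_d(\chi)=\prod_{k=1}^{d}\frac1{\chi+k\hbar}\quad(d\ge0),\qquad
\gamma_d(\chi)=\prod_{k=0}^{-d-1}(\chi-k\hbar)\quad(d<0).
\end{equation}
Fix a positive definite $W$-invariant quadratic form $\omega(x)=|x|^2$ on $\ft$. Define rational functions $J_\beta(a)$, zero for $\beta\notin Q_+^\vee$, by $J_0=1$ and the Toda recursion
\begin{equation}\label{eq:recursion}
\big(|a+\hbar\beta|^2-|a|^2\big)J_\beta(a)=\sum_i|\alpha_i^\vee|^2J_{\beta-\alpha_i^\vee}(a).
\end{equation}
The closed orbits of $X$ have base points $z_\sigma$ (Section~\ref{sec:orbits}), and a $G\times G$-equivariant class is determined by its restrictions to these points. Define
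\begin{equation}\label{eq:I}
I_\sigma=\sum_{\beta,\beta'\in Q_+^\vee}J_\beta(a)J_{\beta'}(-b)
\sum_{\substack{d\in\Z^m\\ \sum d_jv_j=\beta+\beta'}}y^d\prod_{j=1}^m\gamma_{d_j}\big(D_j|_{z_\sigma}\big).
\end{equation}
Let $\M_\eta$ be the fundamental solution of the quantum connection (Section~\ref{sec:fundamental}). Then $\M_\eta(1)$ is the $J$-function, and the vectors $\hbar\M_\eta(\Upsilon)$ with $\Upsilon$ polynomial in $\hbar$ form Givental's Lagrangian cone.

\begin{Theorem}\label{thm:mirror}
There are $\eta\in H_{G\times G}(X)\nov$ and $\Upsilon\in H_{G\times G}(X)[\hbar]\nov$, with constant terms $0$ and $1$, such that
\[
\M_\eta(\Upsilon)|_{z_\sigma}=I_\sigma\qquad\text{for all }\sigma .
\]
If $X$ is Fano, then $\eta=0$ and $\Upsilon=1$, so that \eqref{eq:I} is the small equivariant $J$-function of $X$.
\end{Theorem}

The series~\eqref{eq:I} has the shape of Brown's $I$-function~\cite{Bro} for a toric bundle over $G/B\times G/B$, although $X$ is not such a bundle when $G\ne T$.

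\subsection{$\tau$-functions and the presentation}

Loop rotation quantizes $H_*^G(\Gr)$ and so gives it a Poisson bracket. For $\varphi\in\Q[\ft]^W\subset H_*^G(\Gr)$, put
\begin{equation}\label{eq:Theta}
\Theta=\sum_{j=1}^my_j\tau_j,\qquad
\varphi^\Theta=\varphi+\{\Theta,\varphi\}+\frac1{2!}\{\Theta,\{\Theta,\varphi\}\}+\cdots .
\end{equation}
The sum is finite and lies in $\sR$. Let $\varphi_1,\dots,\varphi_r$ be homogeneous generators of $\Q[\ft]^W$.

\begin{Theorem}\label{thm:presentation}
Let $\eta$ be as in Theorem~{\rm\ref{thm:mirror}}. Then $\Phi(\varphi^\Theta)=\varphi(b)$ for all $\varphi\in\Q[\ft]^W$. In particular, the non-equivariant quantum cohomology is
\[
QH(X)_\eta\cong\widehat\sR\big/\big(\ft^*,\varphi_1^\Theta,\dots,\varphi_r^\Theta\big).
\]
\end{Theorem}

Let $F_\varphi(p,Q)$ be the conserved quantity of the Toda lattice with $F_\varphi(p,0)=\varphi(p)$. It is a polynomial in $p\in\ft$ and the $Q_i=Q^{\alpha_i^\vee}$, and $F_\omega=|p|^2-\sum_i|\alpha_i^\vee|^2Q_i$.

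\begin{Corollary}\label{cor:fano}
Let $X$ be Fano, for instance a wonderful compactification, and consider its small quantum cohomology over $\Q[\NE]$.
\begin{enumerate}
\item[$(1)$] We have $QH_{T\times G}(X)\cong\sR$ with $D_j=y_j\tau_j$. Setting the Novikov variables equal to $1$ gives $H_*^T(\Gr)$, with no localization or completion.
\item[$(2)$] After adjoining all $y_j^{\pm1}$ and $D_j^{-1}$, the ring $QH_{G\times G}(X)$ becomes $\Q[y^{\pm1}][p][Q^\mu\mid\mu\in N]$, with
\[
D_j=y_jQ^{-v_j},\qquad \varphi(a)=F_\varphi(p,Q),\qquad
\varphi(b)=F_\varphi\Big(p-\sum_jD_jv_j,\,Q\Big).
\]
\item[$(3)$] The component along $1$ of the non-equivariant $J$-function is the constant term in $Q$ of
\[
\Big(\sum_\beta J_\beta(0)Q^\beta\Big)^2\exp\Big(\frac1\hbar\sum_jy_jQ^{-v_j}\Big).
\]
\end{enumerate}
\end{Corollary}

Here is the plan of the proofs. The map $\Phi$ is the nonabelian form of Seidel's representation~\cite{Se}. Such a map was predicted by Teleman~\cite{Te} and has been constructed, in various degrees of generality, in \cite{CCL,Ch,CL,GMP}. We compute its leading terms and find that they match the decomposition of $X$ into $B\times G$-orbits. This proves Theorem~\ref{thm:main}.

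For Theorem~\ref{thm:mirror} we borrow Iritani's idea~\cite{Ir} of seeking a point of the cone on which $\hbar\,\partial/\partial y_j$ acts as a shift operator; here that operator is $\tau_j$. For a nonabelian group these equations leave an arbitrary series in $b$ undetermined. The decisive step is to show that a solution lying on the cone satisfies further equations, which quantize Theorem~\ref{thm:presentation}. They force the unknown series to solve a second Toda lattice.

\subsection{Organization}

Section~\ref{sec:prelim} collects facts on $X$ and $\Gr$, and Section~\ref{sec:shift} introduces the shift operators. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}. In Section~\ref{sec:toda} we derive equations for the series~\eqref{eq:I} from the Toda lattice. Theorems~\ref{thm:mirror} and~\ref{thm:presentation} are proved in Section~\ref{sec:mirror}. Section~\ref{sec:fano} treats the Fano case and examples. Appendix~\ref{sec:appendix} contains the geometric construction of the shift operators.

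\subsection*{List of symbols}
\begin{itemize}\itemsep=0pt
\item $\Sigma$, $z_\sigma$, $n^\sigma$, $\delta_j$: the fan of $X$, base points and their weights, Section~\ref{sec:orbits},
\item $t_\nu$, $\sA$: fixed point classes and the convolution algebra, Section~\ref{sec:rees},
\item $\M_\eta$, $\nabla_j$: fundamental solution and divisor operators, Section~\ref{sec:fundamental},
\item $\cS_\xi$, $\bS_\xi$: shift operators, Section~\ref{sec:shiftdef},
\item $\Delta_j$, $\cE$: Section~\ref{sec:mellin},
\item $V$, $\ell_j$: Section~\ref{sec:cone}.
\end{itemize}

\section{Regular compactifications and the affine Grassmannian}\label{sec:prelim}

This section compares the effective cone of $X$ with the closure order on the orbits in $\Gr$.

\subsection{Orbits and fixed points}\label{sec:orbits}

The action is $(g,g')x=gxg'^{-1}$. We use the following standard facts; see \cite[Section~3 and Appendix]{Br} and \cite[Chapter~6]{BK}.

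\begin{enumerate}
\item[(R1)] The $v_j$ are the primitive generators of the rays of a smooth fan $\Sigma$ subdividing the dominant chamber, and $W\Sigma$ is the fan of the closure of $T$ in $X$. We view cones as subsets of $\{1,\dots,m\}$. If $\lambda$ is dominant, then $\lambda=\sum_jn_j(\lambda)v_j$, and $\kappa=\{j\mid n_j(\lambda)>0\}$ is a cone. The point $z_\kappa=\lambda(0)$ depends only on $\kappa$. These points represent the orbits, and the orbit of $z_\kappa$ has closure $D_\kappa=\bigcap_{j\in\kappa}D_j$.
\item[(R2)] Let $P_\kappa\supset B$ and $P_\kappa^-$ be the opposite parabolic subgroups defined by $\lambda$, and let $T_\kappa$ be the torus generated by the $v_j$ with $j\in\kappa$. The stabilizer of $z_\kappa$ consists of the pairs in $P_\kappa^-\times P_\kappa$ whose Levi components agree modulo $T_\kappa$. The projection of the orbit to $G/P_\kappa^-$ extends to a fibration $\pi\colon D_\kappa\to G/P_\kappa^-$.
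\item[(R3)] The $T\times T$-fixed points are the $(w,w')z_\sigma$, where $w,w'\in W$ and $\sigma$ is a maximal cone. For $x\in\ft$, let $n^\sigma(x)\in\Q^m$ be the coordinate vector of $x$ in the basis $(v_j)_{j\in\sigma}$, extended by zeros. Then
\[
\delta_j:=D_j|_{z_\sigma}=n_j^\sigma(a-b).
\]
The tangent weights at $z_\sigma$ are $\alpha(a)$ and $-\alpha(b)$ for the roots $\alpha>0$, and $\delta_j$ for $j\in\sigma$.
\end{enumerate}

The letter $\sigma$ always denotes a maximal cone. Let $2\rho$ be the sum of the positive roots. By (R3),
\begin{equation}\label{eq:c1}
\sum_j\delta_jv_j=a-b,\qquad c_1(X)=\sum_j\big(1+2\rho(v_j)\big)D_j .
\end{equation}

\subsection{Curve classes}

The group $\mathrm{Pic}(G)$ is finite and $X$ has a cell decomposition. Hence a class in $H_2(X,\Z)$ is indeed determined by its intersection numbers with the $D_j$. Fix an ample divisor $\sum_jc_jD_j$. We call $c\cdot d$ the \emph{order} of $y^d$. Nonzero elements of $\NE$ have positive order, and there are finitely many of each order.

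\begin{Lemma}\label{lem:effective}
\begin{enumerate}
\item[$(1)$] If $0\ne\beta\in Q_+^\vee$, then $n^\sigma(\beta)\in\NE\setminus\{0\}$.
\item[$(2)$] If $\lambda$ is dominant, then $n(\lambda)-n^\sigma(\lambda)\in\NE$, and this class is zero exactly when $\lambda\in\sigma$.
\item[$(3)$] If $\lambda_1,\dots,\lambda_k,\mu$ are dominant and $\sum\lambda_i-\mu\in Q_+^\vee$, then $\sum n(\lambda_i)-n(\mu)\in\NE$.
\item[$(4)$] Every nonzero $d\in\NE$ has a positive coordinate.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $C\cong\PP^1$ be a $T\times T$-stable curve with fixed points $x,x'$ and tangent weight $\chi$ at $x$. Then $D_j|_x-D_j|_{x'}=(D_j\cdot C)\chi$.

(1) For $\alpha>0$, the curve in the closed orbit joining $z_\sigma$ to $(s_\alpha,1)z_\sigma$ therefore has class $n^\sigma(\alpha^\vee)$.

(2) Move along a segment from a general point of $\sigma$ to $\lambda$. Suppose it crosses a wall from $\sigma'$ to $\sigma''$. The toric curve $C$ of this wall gives $n^{\sigma''}(\lambda)-n^{\sigma'}(\lambda)=\chi(\lambda)[C]$, where $\chi$ is the primitive equation of the wall that is positive inside $\sigma''$. Here $\chi(\lambda)>0$. Now sum over the walls.

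(3) Choose $\sigma$ containing $\mu$. The class is $\sum\big(n(\lambda_i)-n^\sigma(\lambda_i)\big)+n^\sigma\big(\sum\lambda_i-\mu\big)$.

(4) Fix $\sigma$. Since $v_j-wv_j\in Q_+^\vee$, parts (1) and (2) give $c_j=c\cdot n(v_j)\ge c\cdot n^\sigma(wv_j)$ for all $w\in W$. Averaging over $w$, we get $c_j\ge\chi(v_j)$ for a $W$-invariant linear form $\chi$ independent of $j$. A multiple of $\chi$ is a character of $G$, so $\sum\chi(v_j)D_j$ is numerically trivial. Thus $\sum_j(c_j-\chi(v_j))d_j>0$, and the coefficients $c_j-\chi(v_j)$ are nonnegative.
\end{proof}

\subsection{The Rees algebra}\label{sec:rees}

Let $\Gr=G(\!(s)\!)/G[\![s]\!]$, with its reduced structure. Loop rotation $\C^\times$ is normalized so that the function $s$ has weight $-\hbar$. The class $\xi_\nu$ is that of the closure of the Iwahori orbit of $s^\nu$. For dominant $\lambda$, with cone $\kappa$ as in (R1), the orbit $\Gr^\lambda=G[\![s]\!]s^\lambda$ is an affine bundle over $G/P_\kappa^-$, and the Iwahori orbit of $s^{w\lambda}$ is the preimage of $BwP_\kappa^-/P_\kappa^-$. The tangent weights of $\Gr^\lambda$ at $s^\lambda$ are
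\begin{equation}\label{eq:tangent}
\alpha-k\hbar,\qquad \alpha>0,\quad 0\le k<\alpha(\lambda).
\end{equation}

By localization, every $\xi\in h_*^{T\times\C^\times}(\Gr)$ is a finite sum $\sum c_\nu(a,\hbar)t_\nu$, where $t_\nu$ is the class of the point $s^\nu$. The coefficients are regular at $\hbar=0$. The class $\xi$ is supported on $\oGr^\lambda$ if and only if every $\nu$ with $c_\nu\ne0$ satisfies $\lambda-W\nu\subset Q_+^\vee$. At $\hbar=0$ the Pontryagin product is given by $t_\mu t_\nu=t_{\mu+\nu}$ (see~\cite{LSS}).

The $W$-invariant part $\sA=H_*^{G\times\C^\times}(\Gr)$ is an algebra under convolution, which is given by the additional rule $t_\nu\,c(a)=c(a-\hbar\nu)\,t_\nu$ (see~\cite{BFM,GMP}). The quotient $\sA/\hbar\sA=H_*^G(\Gr)$ is commutative, and its Poisson bracket is induced by $\hbar^{-1}[\ ,\ ]$. We have $\tau_\lambda\tau_\mu=\tau_{\lambda+\mu}$ in $\sA$, because the convolution map onto $\oGr^{\lambda+\mu}$ is birational. We lift~\eqref{eq:Theta} to $\sA$ by
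\[
\varphi^\Theta=\sum_{k\ge0}\frac1{k!}\big(\hbar^{-1}\operatorname{ad}\Theta\big)^k\varphi=\sum_{e\in\Z_{\ge0}^m}y^e\zeta_e,\qquad\zeta_e\in\sA .
\]

\begin{Lemma}\label{lem:rees}
The module $\sR$ is a subalgebra. The class $\zeta_e$ is supported on $\oGr^\lambda$ with $\lambda=\sum e_jv_j$, we have $e-n(\lambda)\in\NE$, and $\zeta_e=0$ if $\sum e_j>\deg\varphi$. In particular, the element~\eqref{eq:Theta} lies in $\sR$.
\end{Lemma}

\begin{proof}
By Lemma~\ref{lem:effective}(3), $\sR$ is the sum of the modules $\Q[\NE]\,y^{n(\lambda)}h_*^T(\oGr^\lambda)$ over dominant $\lambda$. The product of classes supported on $\oGr^\lambda$ and $\oGr^\mu$ is supported on $\oGr^{\lambda+\mu}$. Together with Lemma~\ref{lem:effective}(3), this gives everything except the vanishing. For homogeneous $\varphi$, the class $\zeta_e$ has complex dimension $\dim\Gr^\lambda+\sum e_j-\deg\varphi$. It vanishes when this exceeds $\dim\Gr^\lambda$.
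\end{proof}

\section{Shift operators}\label{sec:shift}

We need shift operators for both $X$ and the flag variety. In this section $Y$ is any smooth projective $G\times G$-variety with finitely many $T\times T$-fixed points. We let $D_1,\dots,D_m$ be Chern classes of equivariant line bundles that span $H^2(Y)$, and we record curve classes as before.

\subsection{The fundamental solution}\label{sec:fundamental}

For a weight or first Chern class $\chi$, put $\mathsf e(\chi)=\chi$ if $h=H$ and $\mathsf e(\chi)=1-\mathrm e^{-\chi}$ if $h=K$. When $h=K$, each factor $\chi\pm k\hbar$ in~\eqref{eq:gamma} is replaced by $\mathsf e(\chi\pm k\hbar)$. Define
\begin{equation}\label{eq:M}
\M_\eta(u)=u+\sum_{(d,k)\ne(0,0)}\frac{y^d}{k!}\,(\ev_2)_*\left(\frac{\ev_1^*u\,\prod_{i=3}^{k+2}\ev_i^*\eta}{\mathsf e(\hbar-\psi_2)}\right),
\end{equation}
where we push forward from $\overline M_{0,k+2}(Y,d)$ using the virtual class or the virtual structure sheaf. The restriction of each coefficient to a fixed point is a rational function. Write $\overline\M_\eta$ for the same operator with $-\hbar$ in place of $\hbar$, and $(\ ,\ )$ for the classical pairing. By \cite{Gi1} in cohomology, and by \cite{Lee} and \cite[Section~2]{IMT} in $K$-theory,
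\begin{equation}\label{eq:Mprops}
\mathsf e(\hbar)\,\partial_\phi\M_\eta=\M_\eta\circ(\phi\,\star_\eta),\qquad
\big(\M_\eta u,\overline\M_\eta u'\big)=(\mathsf G_\eta u,u').
\end{equation}
Here $\partial_\phi$ is the derivative in $\eta$ along a class $\phi$. The operator $\mathsf G_\eta$ is the identity in cohomology, and in $K$-theory it is~\eqref{eq:M} with the denominator omitted.

In cohomology, put $\nabla_j=\hbar y_j\partial_{y_j}+D_j$. The divisor and string equations give
\begin{equation}\label{eq:divisor}
\nabla_j\circ\M_\eta=\M_\eta\circ\big(\hbar y_j\partial_{y_j}+(D_j+y_j\partial_{y_j}\eta)\,\star_\eta\big),\qquad
\M_\eta(1)=1+\eta/\hbar+O(\hbar^{-2}).
\end{equation}

\subsection{Construction of $\Phi$}\label{sec:shiftdef}

We let $\nu\in N$ act through the first factor of $T\times T$. On series of localized classes, define
\begin{equation}\label{eq:S}
(\cS_\nu g)|_x=\prod_jy_j^{-D_j|_x(\nu)}\prod_{\chi}\gamma_{-\chi(\nu)}(\chi)\cdot g|_x(a-\hbar\nu),
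\end{equation}
where $x$ is a fixed point and $\chi$ runs over its tangent weights (compare \cite{BMO,Ir}). We allow series whose exponents lie in finitely many translates of $\NE$. The identity
\begin{equation}\label{eq:cocycle}
\gamma_d(\chi)\,\gamma_{d'}(\chi+d\hbar)=\gamma_{d+d'}(\chi)
\end{equation}
gives $\cS_\mu\cS_\nu=\cS_{\mu+\nu}$. For $\xi=\sum c_\nu t_\nu$, put
\[
\cS_\xi=\sum_\nu c_\nu\cS_\nu,\qquad \bS_\xi=\M_\eta^{-1}\circ\cS_\xi\circ\M_\eta,\qquad \bS_\nu=\bS_{t_\nu}.
\]
In cohomology, $\xi\mapsto\cS_\xi$ is an action of $\sA$, and by~\eqref{eq:S} it commutes with every $\nabla_j$.

\begin{Proposition}\label{prop:shift}
\begin{enumerate}
\item[$(1)$] For $\xi\in h_*^{T\times\C^\times}(\Gr)$ and $u\in h_{G\times G\times\C^\times}(Y)$, the coefficients of $\bS_\xi(u)$ lie in $h_{T\times G\times\C^\times}(Y)$, without localization.
\item[$(2)$] The operator $\bS_\nu$ preserves series with coefficients in $h_{T\times T\times\C^\times}(Y)$. At $\hbar=0$ it commutes with quantum multiplication.
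\end{enumerate}
\end{Proposition}

See Appendix~\ref{sec:appendix} for the proof. We define
\[
\Phi(\xi)=\bS_\xi(1)|_{\hbar=0}\qquad\text{for }\xi\in h_*^T(\Gr),
\]
using any loop-equivariant lift of $\xi$, and extend it linearly in $y$. Then $\Phi(\xi)=\sum c_\nu(a,0)\Phi(t_\nu)$. By part~(2), $\Phi(t_{\mu+\nu})=\Phi(t_\mu)\star_\eta\Phi(t_\nu)$, so $\Phi$ is a homomorphism of $h_T$-algebras.

The Weyl group of the first factor commutes with $\M_\eta$ and conjugates $\cS_\nu$ to $\cS_{w\nu}$. Hence $\Phi$ is $W$-equivariant, and for $\xi\in\sA$ the operator $\bS_\xi$ preserves series with coefficients in $H_{G\times G}(Y)[\hbar]$.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We return to $Y=X$. We first compute $\Phi$ modulo $\fm$, and then show that the result is bijective.

\subsection{Leading terms}

\begin{Lemma}\label{lem:leading}
Let $\xi\in h_*^{T\times\C^\times}(\oGr^\lambda)$, and let $f$ be its restriction to the smooth open subset $\Gr^\lambda$. Then all exponents of $y$ in the operator $y^{n(\lambda)}\cS_\xi$ lie in $\NE$. Its constant term at $x=(w,w')z_\sigma$ is
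\begin{equation}\label{eq:leading}
g\longmapsto f|_{s^{w\lambda}}\prod_{j=1}^m\gamma_{-n_j(\lambda)}(D_j|_x)\cdot g(a-\hbar w\lambda).
\end{equation}
\end{Lemma}

\begin{proof}
By (R3), the term $c_\nu\cS_\nu$ contributes the exponent
\[
n(\lambda)-n^\sigma(w^{-1}\nu)=\big(n(\lambda)-n^\sigma(\lambda)\big)+n^\sigma(\lambda-w^{-1}\nu).
\]
By Lemma~\ref{lem:effective} this is effective, and it vanishes exactly when $\nu=w\lambda$ and $\lambda\in\sigma$. If $\lambda\notin\sigma$, then $n_j(\lambda)>0$ for some $j\notin\sigma$, so \eqref{eq:leading} is zero as required. Let $\lambda\in\sigma$. By~\eqref{eq:tangent},
\[
c_{w\lambda}=f|_{s^{w\lambda}}\prod_{\alpha>0}\gamma_{-\alpha(\lambda)}(w\alpha)^{-1}.
\]
This denominator cancels the factors of~\eqref{eq:S} that come from the tangent weights $(w\alpha)(a)$. The weights depending only on $b$ contribute $1$, and the weights $D_j|_x$ give~\eqref{eq:leading}.
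\end{proof}

Since $\M_\eta\equiv1\pmod\fm$, it follows that $\Phi$ maps $\sR$ into $h_{T\times G}(X)\nov$, and that
\begin{equation}\label{eq:classical}
\Phi\big(y^{n(\lambda)}\xi\big)\big|_x\equiv f|_{s^{w\lambda}}\prod_j\mathsf e(D_j|_x)^{n_j(\lambda)}\pmod\fm .
\end{equation}
Take $\xi=\xi_\nu$ with $\nu=u\lambda$, $u\in W$, and let $\kappa$ be the cone of $\lambda$. Then $f$ is the pullback of the class of the Schubert variety $S=\overline{BuP_\kappa^-/P_\kappa^-}$. We also have $X_\nu=\pi^{-1}(S)\subset D_\kappa$, so that
\[
[X_\nu]|_x=f|_{s^{w\lambda}}\prod_{j\in\kappa}\mathsf e(D_j|_x).
\]
Restriction to the fixed points is injective, and \eqref{eq:schubert} follows. In particular, $\Phi(y_j\tau_j)\equiv[D_j]$. In $K$-theory, $\Phi(1-y_j\tau_j)\equiv[\mathscr O(-D_j)]$ is therefore a unit.

\subsection{Bijectivity}

Let $\sR'=\sR$ if $h=H$, and $\sR'=\sR[(1-y_j\tau_j)^{-1}\mid 1\le j\le m]$ if $h=K$.

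\begin{Lemma}\label{lem:classical}
The induced map $\overline\Phi\colon\sR'/\fm\sR'\to h_{T\times G}(X)$ is bijective.
\end{Lemma}

\begin{proof}
It is enough to prove injectivity on $\sR/\fm\sR$. An element of this ring is a finite family of classes $f_\lambda\in h_T(\Gr^\lambda)$. At $x=(w,w')z_\sigma$, the elements $\mathsf e(D_j|_x)$ with $j\in\sigma$ are algebraically independent over the functions of $a$. If the family lies in the kernel, then \eqref{eq:classical} gives $f_\lambda|_{s^{w\lambda}}=0$ for all $\lambda\in\sigma$. Since $w$ and $\sigma$ are arbitrary, every $f_\lambda$ vanishes.

For surjectivity, filter $X$ by closed unions of $B\times G$-orbits, adding one orbit at a time. By the localization sequences, it suffices to show the following for each orbit $O=Bwz_\kappa G$: the elements of the image that are supported on $\overline O$ restrict onto $h_{T\times G}(O)$.

By (R2), $O$ is the product of a $T$-module and the $T\times G$-orbit $wz_\kappa G$. The stabilizer of $wz_\kappa$ in $T\times G$ is, up to a unipotent radical, a torus which is an extension of $T$ by $T_\kappa$. The characters of the line bundles $\mathscr O(D_j)$ with $j\in\kappa$ restrict to a basis of the character lattice of $T_\kappa$. Hence
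\[
H_{T\times G}(O)=H_T[D_j\mid j\in\kappa],\qquad K_{T\times G}(O)=K_T\big[\mathscr O(D_j)^{\pm1}\mid j\in\kappa\big].
\]
The image of $\overline\Phi$ is an $h_T$-subalgebra containing these generators. It contains $[\overline O]$ by~\eqref{eq:schubert} with $\nu=w\sum_{j\in\kappa}v_j$. The multiples of $[\overline O]$ give what we need.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider the map $\sR'/\fm^k\sR'\to h_{T\times G}(X)\otimes\Q[\NE]/\fm^k$. It is bijective modulo the nilpotent ideal $\fm$ by Lemma~\ref{lem:classical}, and its target is free over $\Q[\NE]/\fm^k$. So it is bijective. Now pass to the limit over $k$.
\end{proof}

\begin{Remark}
The congruence~\eqref{eq:schubert} is not an equality in general, even for toric surfaces. The rest of the paper concerns cohomology; we do not prove $K$-theoretic versions of Theorems~\ref{thm:mirror} and~\ref{thm:presentation}.
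\end{Remark}

\section{Toda lattice and the series $I_\sigma$}\label{sec:toda}

From now on $h=H$, and degrees are complex degrees. We obtain equations for $I_\sigma$ by transporting known equations from the flag variety.

\subsection{The flag variety}

Let $\sB=G/B^-$, with the second copy of $G$ acting trivially. The tangent weights at the base point are the positive roots. Let $p\in H_G^2(\sB)\otimes\ft$ be the class that restricts to $a$ at the base point. We record degrees with respect to $p$ by monomials $Q^\mu$ with $\mu\in N$, and put $\deg Q^\mu=2\rho(\mu)$. The effective monoid is $Q_+^\vee$. At the base point, \eqref{eq:S} reads
\begin{equation}\label{eq:SB}
\cS^\sB_\nu g=Q^{-\nu}\prod_{\alpha>0}\gamma_{-\alpha(\nu)}(\alpha)\cdot g(a-\hbar\nu).
\end{equation}
Let $\partial$ be the $\ft$-valued derivation $Q^\mu\mapsto\mu Q^\mu$, and put
\[
\hat p=p+\hbar\partial,\qquad \tilde p=\hat p-\sum_jy_jQ^{-v_j}v_j,\qquad U=\sum_i|\alpha_i^\vee|^2Q_i .
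\]
Here the $y_j$ are just parameters.

By a theorem of Kim~\cite{Kim}, due to Givental and Kim~\cite{GK} in type $A$, the ring $QH_G(\sB)$ is the polynomial ring in $p$ and the $Q_i$, and $\varphi(a)=F_\varphi(p,Q)$ in it. Let $J=\M_0(1)$ be the $J$-function of $\sB$. By~\eqref{eq:divisor} and induction on the degree, there is a noncommutative polynomial $\hat F_\varphi$ over $\Q[\hbar]$, with classical limit $F_\varphi$, such that
\[
\hat F_\varphi(\hat p,Q)J=\varphi(a)J.
\]
For $\varphi=\omega$, equation~\eqref{eq:divisor} gives $\hat F_\omega=|\hat p|^2-U$. So the restriction of $J$ to the base point satisfies~\eqref{eq:recursion} and equals $J(a):=\sum_\beta J_\beta(a)Q^\beta$.

Parts (1) and (3) of the next lemma are forms of Peterson's theorem (compare \cite{Ch,GMP}).

\begin{Lemma}\label{lem:flag}
\begin{enumerate}
\item[$(1)$] $\cS^\sB_{\tau_\lambda}J=Q^{-\lambda}J$ for dominant $\lambda$.
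\item[$(2)$] $\cS^\sB_{\varphi^\Theta}J=\hat F_\varphi(\tilde p,Q)J$.
\item[$(3)$] The map $\Phi^\sB$ identifies $H_*^G(\Gr)[\tau_1^{-1},\dots,\tau_m^{-1}]$ with $\Q[p][Q^\mu\mid\mu\in N]$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\xi$ be supported on $\oGr^\lambda$, with restriction $f$ to $\Gr^\lambda$. Argue as in Lemma~\ref{lem:leading}, using~\eqref{eq:SB}. We find that $Q^\lambda\bS^\sB_\xi(1)$ has exponents in $Q_+^\vee$, and that its constant term restricts to $f|_{s^{w\lambda}}$ at the point $w$.

(1) For $\xi=\tau_\lambda$ this series has degree $0$ and constant term $1$. Its coefficients are non-localized by Proposition~\ref{prop:shift}, and $\deg Q_i>0$. So it equals $1$.

(2) The operators $\cS^\sB_\xi$ commute with $\hat p$ and $Q^\mu$. Hence, if $\xi$ and $\xi'$ act on $J$ as expressions $A$ and $A'$ in $\hat p$ and the $Q^\mu$, then $\xi\xi'$ acts on $J$ as $A'A$. By (1), $\Theta$ acts as $\vartheta=\sum y_jQ^{-v_j}$. So $\hbar^{-1}\operatorname{ad}\Theta$ corresponds to the derivation $A\mapsto\hbar^{-1}[A,\vartheta]$. Its exponential fixes $Q^\mu$ and sends $\hat p$ to $\tilde p$.

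(3) By (1) the image contains every $Q^\mu$. For regular $\lambda$, each $f\in H_G(\sB)=H_G(\Gr^\lambda)$ extends to a class $\xi$ on $\oGr^\lambda$, and $Q^\lambda\Phi^\sB(\xi)\equiv f$ modulo the $Q_i$. Surjectivity follows by induction on the degree. Both rings are domains of transcendence degree $2r$, so the map is also injective.
\end{proof}

\subsection{A formal Mellin transform}\label{sec:mellin}

On localized classes of $X$, consider the operators
\[
\Delta_j=\nabla_j-y_j\cS_{\tau_j},\qquad \Omega_\varphi=\cS_{\varphi^\Theta}-\varphi(b).
\]
They act on each fixed point separately. Their exponents lie in $\NE$ by Lemmas~\ref{lem:rees} and~\ref{lem:leading}. Fix $\sigma$. For $\mu\in N$ put
\[
E_\mu=\sum_{d\in\Z^m,\ \sum d_jv_j=\mu}y^d\prod_j\gamma_{d_j}(\delta_j).
\]
For $j\notin\sigma$ we have $\delta_j=0$, so only $d_j\ge0$ contributes. Moreover
\[
d=n^\sigma(\mu)+\sum_{j\notin\sigma}d_j\big(n(v_j)-n^\sigma(v_j)\big).
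\]
By Lemma~\ref{lem:effective}, the exponents of $E_\mu$ lie in $n^\sigma(\mu)+\NE$. Hence the map
\[
\cE\Big(\sum_\mu g_\mu Q^\mu\Big)=\sum_\mu g_\mu E_\mu,\qquad g_\mu\in\Q(a,b,\hbar),
\]
is defined on series supported in finitely many translates of $Q_+^\vee$. We extend it linearly in $y$. Then $I_\sigma=\cE\big(J(a)J(-b)\big)$, and this series has exponents in $\NE$ and constant term $1$.

\begin{Proposition}\label{prop:mellin}
Let $C$ be a series as above whose coefficients do not depend on $a$. At the point $z_\sigma$ we have
\[
\Delta_j\,\cE\big(J(a)C\big)=0,\qquad
\Omega_\omega\,\cE\big(J(a)C\big)=\cE\Big(J(a)\cdot\big(|\hbar\partial-b|^2-U-|b|^2\big)C\Big).
\]
In particular, $\Delta_jI_\sigma=0$ and $\Omega_\omega I_\sigma=0$.
\end{Proposition}

\begin{proof}
By~\eqref{eq:cocycle},
\[
y^{-n^\sigma(\nu)}\prod_{j\in\sigma}\gamma_{-n_j^\sigma(\nu)}(\delta_j)\cdot E_\mu(a-\hbar\nu)=E_{\mu-\nu}.
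\]
Comparing \eqref{eq:S} at $z_\sigma$ with~\eqref{eq:SB}, we obtain
\begin{equation}\label{eq:intertwine}
\cS_\xi\circ\cE=\cE\circ\cS_\xi^\sB .
\end{equation}
Next, $(\delta_j+d\hbar)\gamma_d(\delta_j)=\gamma_{d-1}(\delta_j)$ gives $\nabla_jE_\mu=y_jE_{\mu-v_j}$. With~\eqref{eq:intertwine} and Lemma~\ref{lem:flag}(1), this proves the first equation.

By~\eqref{eq:c1}, $\sum_jv_j\nabla_jE_\mu=(a-b+\hbar\mu)E_\mu$. So $\cE$ kills the image of each component of the operator $a-b+\hbar\partial-\sum y_jQ^{-v_j}v_j$. By the Leibniz rule,
\[
\cE\big((\tilde pg)\cdot g'\big)=-\cE\big(g\cdot(\hbar\partial-b)g'\big)
\]
for all series $g,g'$. By~\eqref{eq:intertwine} and Lemma~\ref{lem:flag}(2),
\[
\cS_{\omega^\Theta}\,\cE\big(J(a)C\big)=\cE\Big(\big((|\tilde p|^2-U)J(a)\big)\cdot C\Big).
\]
Moving $\tilde p$ across twice gives the second equation. For $C=J(-b)$ its right-hand side vanishes by~\eqref{eq:recursion}.
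\end{proof}

\section{Proof of Theorems~\ref{thm:mirror} and~\ref{thm:presentation}}\label{sec:mirror}

We construct a point of the cone that satisfies the equations of Proposition~\ref{prop:mellin}, and then show that these equations have only one solution with constant term $1$.

\subsection{A solution on the cone}\label{sec:cone}

Put $V=H_{G\times G}(X)[\hbar]$ and $\deg y_j=1+2\rho(v_j)$. By~\eqref{eq:c1}, each $\cS_\nu$ has degree $0$, so $\Delta_j$ has degree $1$. By~\eqref{eq:divisor} and Section~\ref{sec:shiftdef}, the operators $\Delta_j$ and $\Omega_\varphi$ preserve the space $\M_\eta(V\nov)$ for every $\eta$. The coefficients of lowest order of an element of this space lie in $V$.

The $\tau_j$ commute with one another, and $\nabla_j$ commutes with the action of $\sA$. Also $\hbar y_j\partial_{y_j}\varphi^\Theta=[y_j\tau_j,\varphi^\Theta]$. Therefore
\begin{equation}\label{eq:commute}
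[\Delta_i,\Delta_j]=0,\qquad[\Delta_j,\Omega_\varphi]=0 .
\end{equation}
By Lemma~\ref{lem:leading}, for a localized class $g$ we have
\begin{equation}\label{eq:ell}
\Delta_j(y^dg)=\hbar\,y^d(d_j-\ell_j)g+(\text{higher order}),
\end{equation}
where the operator $\ell_j$ is given at $z_\sigma$ by
\[
\ell_jg=\hbar^{-1}\delta_j\big(g(a-\hbar v_j)-g(a)\big).
\]

\begin{Lemma}\label{lem:ell}
The $\ell_j$ are commuting endomorphisms of $V$. For every integer $k>0$, the operator $k-\ell_j$ is bijective on $V$.
\end{Lemma}

\begin{proof}
The operator $D_j+\hbar\ell_j$ is the constant term of $y_j\bS_{\tau_j}$, so it preserves $V$. At $\hbar=0$ it is multiplication by $D_j$. Hence $\ell_j$ preserves $V$. Commutativity follows from~\eqref{eq:commute}.

The operator $\ell_j$ preserves the finite-dimensional graded pieces of $V$. So it suffices to prove that $k-\ell_j$ is injective on polynomials at each $z_\sigma$. If $j\notin\sigma$, then $\ell_j=0$ there. If $j\in\sigma$, use the coordinates $\delta_i$ $(i\in\sigma)$, $b$ and $\hbar$. Then $\ell_j$ acts only on the variable $\delta_j$, and $\ell_j\delta_j^e=-e\,\delta_j^e+(\text{lower powers})$. Since $k+e>0$, the claim follows.
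\end{proof}

\begin{Proposition}\label{prop:existence}
There are $\eta\in H_{G\times G}(X)\nov$ and $\Upsilon\in V\nov$, homogeneous of degrees $1$ and $0$ and with constant terms $0$ and $1$, such that $\mathbf f=\M_\eta(\Upsilon)$ satisfies $\Delta_j\mathbf f=0$ for all $j$.
\end{Proposition}

\begin{proof}
Start with $\eta=0$ and $\Upsilon=1$. Since $\ell_j1=0$, the series $\Delta_j\mathbf f$ have no constant term. Suppose that they have no terms of order less than $k$, where $k\ge1$. Let $d\in\NE$ have order $k$, and let $R_j$ be the coefficient of $y^d$ in $\Delta_j\mathbf f$. Then $R_j\in V$, and \eqref{eq:commute} gives
\[
(d_i-\ell_i)R_j=(d_j-\ell_j)R_i .
\]
By Lemma~\ref{lem:effective}(4) we can choose $i$ with $d_i>0$. Put $R=(d_i-\ell_i)^{-1}R_i\in V$. By Lemma~\ref{lem:ell}, $(d_j-\ell_j)R=R_j$ for all $j$.

Write $R=R'+\hbar R''$ with $R'\in H_{G\times G}(X)$ and $R''\in V$. Replace $\eta$ by $\eta-y^dR'$ and $\Upsilon$ by $\Upsilon-y^dR''$. This preserves homogeneity, and it changes $\mathbf f$ by $-y^dR/\hbar$ plus terms of higher order. By~\eqref{eq:ell}, it removes the term $y^dR_j$ from each $\Delta_j\mathbf f$. Do this for all $d$ of order $k$, and continue by induction.
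\end{proof}

\begin{Proposition}\label{prop:extra}
This $\mathbf f$ also satisfies $\Omega_\varphi\mathbf f=0$ for all $\varphi\in\Q[\ft]^W$.
\end{Proposition}

\begin{proof}
Suppose not, and let $y^dR$ be a nonzero term of lowest order in $\Omega_\varphi\mathbf f$. Then $R\in V$. By~\eqref{eq:commute} and~\eqref{eq:ell}, $(d_j-\ell_j)R=0$ for all $j$. Lemmas~\ref{lem:effective}(4) and~\ref{lem:ell} force $d=0$. The equations $\ell_jR=0$ then say that $R|_{z_\sigma}$ is invariant under $a\mapsto a-\hbar v_j$ for $j\in\sigma$. So $R|_{z_\sigma}$ does not depend on $a$.

On the other hand, $R$ is the constant term of $\Omega_\varphi(1)$. Consider a term $y^e\zeta_e$ of $\varphi^\Theta$ with $e\ne0$, and put $\lambda=\sum e_jv_j$. By Lemmas~\ref{lem:rees} and~\ref{lem:leading}, it contributes to $R|_{z_\sigma}$ only if $e=n(\lambda)$, and then it contributes a polynomial multiple of some $\delta_j$. The term $e=0$ contributes $\varphi(a)$. Thus $R|_{z_\sigma}\equiv\varphi(a)-\varphi(b)$ modulo the $\delta_j$, so it vanishes at $a=b$. Hence $R|_{z_\sigma}=0$ for all $\sigma$, a contradiction.
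\end{proof}

\subsection{Uniqueness}

\begin{Lemma}\label{lem:unique}
Let $\mathbf g\in\Q(a,b,\hbar)\nov$ have no constant term. If $\mathbf g$ is killed by $\Omega_\omega$ and by all $\Delta_j$, acting at $z_\sigma$, then $\mathbf g=0$.
\end{Lemma}

\begin{proof}
Suppose $y^dg$ is a nonzero term of lowest order. By~\eqref{eq:ell},
\[
(\delta_j+d_j\hbar)\,g(a)=\delta_j\,g(a-\hbar v_j)\qquad\text{for all }j .
\]
For $j\notin\sigma$ this gives $d_j=0$. So $d=n^\sigma(\mu)$ for some $\mu\ne0$. The product $\prod_{j\in\sigma}\gamma_{d_j}(\delta_j)$ satisfies the same equations. The ratio $c$ of $g$ to this product is a rational function invariant under translation of $a$ by $\hbar N$, so it does not depend on $a$.

Thus $y^dg$ is the lowest term of $\cE\big(J(a)\,cQ^\mu\big)$. Since the exponents of $\Omega_\omega$ lie in $\NE$, the coefficient of $y^d$ in $\Omega_\omega\mathbf g$ equals that in $\Omega_\omega\,\cE\big(J(a)\,cQ^\mu\big)$. By Proposition~\ref{prop:mellin}, it is
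\[
\big(|\hbar\mu-b|^2-|b|^2\big)g\ne0,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mirror}]
Take $\eta$, $\Upsilon$ and $\mathbf f$ from Proposition~\ref{prop:existence}. By Propositions~\ref{prop:mellin}, \ref{prop:existence} and~\ref{prop:extra}, Lemma~\ref{lem:unique} applies to $\mathbf f|_{z_\sigma}-I_\sigma$. This proves the first assertion.

Let $X$ be Fano. Then $\deg y^d=c_1(X)\cdot d>0$ for $0\ne d\in\NE$. By homogeneity, $\Upsilon=1$ and $\eta$ is a $\Q$-linear combination of monomials $y^d$ of degree $1$. By~\eqref{eq:divisor}, we can read off $\eta$ from the coefficient of $\hbar^{-1}$ in
\begin{equation}\label{eq:period}
I_\sigma|_{a=b=0}=\sum_{d\in\Z_{\ge0}^m}\ \prod_j\frac{(y_j/\hbar)^{d_j}}{d_j!}\sum_{\beta+\beta'=\sum d_jv_j}J_\beta(0)J_{\beta'}(0).
\end{equation}
A monomial $y^d$ of degree $1$ in this sum would be some $y_j$ with $\rho(v_j)=0$ and $v_j\in Q_+^\vee$. This is impossible because $v_j\ne0$. Hence $\eta=0$.
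\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:presentation}]
Proposition~\ref{prop:extra} says that $\bS_{\varphi^\Theta}(\Upsilon)=\varphi(b)\Upsilon$. Set $\hbar=0$ and write $\Upsilon_0=\Upsilon|_{\hbar=0}$. By Proposition~\ref{prop:shift}(2), we get
\[
\Phi(\varphi^\Theta)\star_\eta\Upsilon_0=\varphi(b)\Upsilon_0 .
\]
The element $\Upsilon_0$ is invertible because $\Upsilon_0\equiv1\pmod\fm$. So $\Phi(\varphi^\Theta)=\varphi(b)$. Since $X$ has no odd cohomology, $H^*(X)$ is the quotient of $H_{T\times G}(X)$ by $\ft^*$ and the $\varphi_i(b)$. The presentation now follows from Theorem~\ref{thm:main}.
\end{proof}

\section{Fano compactifications}\label{sec:fano}

For the wonderful compactification the $v_j$ are the fundamental coweights. By~\eqref{eq:c1}, its anticanonical class corresponds to the weight $2\rho+\sum_j\alpha_j$. This weight is regular dominant, so the variety is Fano (see \cite[Section~6.1]{BK}).

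\begin{proof}[Proof of Corollary~\ref{cor:fano}]
(1) The map $\Phi$ is graded, $\sR$ is nonnegatively graded, and nonzero effective classes have positive degree. So Theorem~\ref{thm:main} holds degree by degree, without completion. By~\eqref{eq:divisor}, the equation $\Delta_j\M_0(1)=0$ says that $D_j=y_j\bS_{\tau_j}(1)$. The specialization $y^d\mapsto1$ sends the basis $y^{n(\nu)}\xi_\nu$ of $\sR$ to the basis $\xi_\nu$ of $H_*^T(\Gr)$.

(2) Taking $W$-invariants and adjoining the $y_j^{\pm1}$ gives $H_*^G(\Gr)[y^{\pm1}]$. Now invert the $\tau_j$ and apply Lemma~\ref{lem:flag}(3). By the other parts of that lemma, $\Phi^\sB$ sends $\tau_j$ to $Q^{-v_j}$ and $\varphi^\Theta$ to $F_\varphi(p-\sum y_jQ^{-v_j}v_j,Q)$. It remains to use Theorem~\ref{thm:presentation}.

(3) This is~\eqref{eq:period}.
\end{proof}

\begin{Example}
Let $X$ be the variety of complete collineations, that is, the wonderful compactification of $\mathrm{PGL}_n$. Its Novikov variables are $q_i=y_i^2/(y_{i-1}y_{i+1})$ for $1\le i<n$, where $y_0=y_n=1$. With $D_0=D_n=1$, Corollary~\ref{cor:fano}(2) gives
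\[
Q_i=q_i\,\frac{D_{i-1}D_{i+1}}{D_i^2}.
\]
This has the form of the substitution in \cite{IIM,IINY}, with boundary divisors in place of $\tau$-functions. Let $L(p,Q)$ be the tridiagonal matrix with diagonal $p_1,\dots,p_n$, superdiagonal $-1$ and subdiagonal $Q_1,\dots,Q_{n-1}$. Define $p'$ by $\sum p_i'=\sum p_i=0$ and $p_i'-p_{i+1}'=p_i-p_{i+1}-D_i$. The relations are
\[
\det\big(\zeta-L(p,Q)\big)=\prod_i(\zeta-a_i),\qquad\det\big(\zeta-L(p',Q)\big)=\prod_i(\zeta-b_i).
\]
For $n=2$, put $P=p_1-p_2$, $A=a_1-a_2$ and $A'=b_1-b_2$. The relations become
\[
P^2-4q/D^2=A^2,\qquad (P-D)^2-4q/D^2=A'^2.
\]
Eliminating $P$ gives $\prod(D\pm A\pm A')=16q$. This is the usual relation for $X=\PP^3$, where $D$ is a quadric.
\end{Example}

\begin{Remark}
Let $f_Q(x)$ be a Laurent polynomial mirror of the flag variety, in the sense that the constant term in $x$ of $\mathrm e^{f_Q/\hbar}$ is $\sum_\beta J_\beta(0)Q^\beta$ (see \cite{Gi2,Ri}). By Corollary~\ref{cor:fano}(3), the Laurent polynomial
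\[
f_Q(x)+f_Q(x')+\sum_jy_jQ^{-v_j}
\]
in the variables $x,x',Q$ is a mirror of the Fano variety $X$ in the same sense.
\end{Remark}

\appendix

\section{Proof of Proposition~\ref{prop:shift}}\label{sec:appendix}

The argument is the localization computation of \cite{BMO,Ir}, carried out over Bott--Samelson varieties as in \cite{Ch,CL}. In cohomology, see also \cite{CCL,GMP}. We give it for both theories at once, using virtual localization \cite{GP,Qu}.

\begin{proof}[Proof of part $(1)$]
We may assume that $\xi$ is a Schubert class. Let $Z\to\Gr$ be a Bott--Samelson resolution of its Schubert variety. Schubert varieties have rational singularities, so in both theories
\[
\xi=\sum_{z\in Z^T}\mathsf e(T_zZ)^{-1}\,t_{\nu(z)},
\]
where $s^{\nu(z)}$ is the image of $z$.

The map $Z\to\Gr$ defines a $T\times\C^\times$-equivariant $G$-bundle on $Z\times\PP^1$, trivialized away from $0$. Let $\mathcal Y\to Z\times\PP^1$ be the associated $Y$-bundle for the first factor of $G\times G$. It is a smooth projective $T\times G\times\C^\times$-variety. Let $\iota_0$ and $\iota_\infty$ be the inclusions of the divisors over $0$ and $\infty$; the second divisor is $Z\times Y$. A $G\times G$-equivariant class $u$ on $Y$ induces a class $\hat u$ on $\mathcal Y$. Define
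\[
\Xi(u)=\sum_{d,k}\frac{y^d}{k!}\,(\mathrm{pr}_Y)_*\,\iota_\infty^*\,(\ev_2)_*\Big(\ev_1^*(\iota_{0*}\iota_0^*\hat u)\prod_{i=3}^{k+2}\ev_i^*\hat\eta\Big).
\]
Here we use the moduli spaces $\overline M_{0,k+2}(\mathcal Y,d)$, where $d$ runs over the classes that project to $[\mathrm{pt}\times\PP^1]$, and $y^d=\prod_jy_j^{\hat D_j\cdot d}$. All the pushforwards are proper. So the coefficients of $\Xi(u)$ lie in $h_{T\times G\times\C^\times}(Y)$.

We compute $(\Xi(u),u')$ by localization for $T\times T\times\C^\times$. A fixed stable map lies over a point $z\in Z^T$; put $\nu=\nu(z)$. It consists of the section defined by a fixed point $x\in Y$, together with possibly empty trees in the fibers over $0$ and $\infty$. The contributions are as follows.
\begin{itemize}
\item Moving $z$ gives $\mathsf e(T_zZ)^{-1}$.
\item The section has degrees $-D_j|_x(\nu)$. A tangent weight $\chi$ at $x$ gives a summand $\mathscr O(-\chi(\nu))$ of its normal bundle. The weights of $H^0$ of this summand are $\chi+k\hbar$ for $0\le k\le-\chi(\nu)$, and those of $H^1$ are $\chi-k\hbar$ for $0<k<\chi(\nu)$. So it contributes $\gamma_{-\chi(\nu)}(\chi)/\mathsf e(\chi)$.
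\item The tangent weight of $\PP^1$ at $0$ is $\hbar$. The factor $\mathsf e(\hbar)$ from $\iota_{0*}$ cancels the contribution of moving the node, or the marked point, along $\PP^1$. Smoothing the node gives $\mathsf e(\hbar-\psi)^{-1}$. The torus acts on this fiber through $a\mapsto a-\hbar\nu$. So the sum over all trees at $0$ is $(\M_\eta u)|_x(a-\hbar\nu)$.
\item In the same way, the sum over all trees at $\infty$ is $(\overline\M_\eta u')|_x$.
\end{itemize}
By \eqref{eq:S} and~\eqref{eq:Mprops}, the total is
\[
(\Xi(u),u')=\big(\cS_\xi\M_\eta u,\overline\M_\eta u'\big)=\big(\mathsf G_\eta\bS_\xi u,u'\big).
\]
Thus $\bS_\xi(u)=\mathsf G_\eta^{-1}\Xi(u)$. The operator $\mathsf G_\eta$ is defined without localization and is congruent to $1$ modulo $\fm$. This proves (1).
\end{proof}

\begin{proof}[Proof of part $(2)$]
Repeat the construction with $Z$ the point $s^\nu$. The structure group reduces to $T$, so $u$ and $\eta$ need only be $T\times T$-equivariant. This gives the first assertion, also with $\eta$ replaced by $\eta+\epsilon\phi$, where $\phi\in h_{T\times T}(Y)$ and $\epsilon^2=0$. In particular, $\partial_\phi\bS_\nu$ is defined without localization. Differentiating $\M_\eta\bS_\nu=\cS_\nu\M_\eta$ and using~\eqref{eq:Mprops}, we obtain
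\[
\bS_\nu\circ(\phi\,\star_\eta)-(\phi\,\star_\eta)\circ\bS_\nu=\mathsf e(\hbar)\,\partial_\phi\bS_\nu .
\]
The right-hand side vanishes at $\hbar=0$.
\end{proof}

\end{document}
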